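\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Definition}[Theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\TDiff}{TDiff}
\DeclareMathOperator{\Symp}{Symp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\ch}{ch}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\spinc}{spin$^c$}

\title[4-manifolds with an $S^2\times S^2$ summand]{On the diffeomorphism groups of 4-manifolds with an $S^2\times S^2$ summand}
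\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We use the Segre classes of the families Dirac operator to turn one family of $4$--manifolds into infinitely many independent ones. We deduce that if $N$ is any closed simply connected $4$--manifold with $b_2(N)>0$, then the Torelli space of $N\#(S^2\times S^2)$ has an infinite Betti number. For $X=\CP^2\#k\CPb$ with $k\ge 2$, we show that $\pi_1\Diff(X)$ has infinite rank, even modulo loops of symplectomorphisms. If $X$ is punctured and a $1$--handle is attached, then the abelianized Torelli group has infinite rank.
\end{abstract}

\maketitle

\section{Introduction}

For a compact oriented smooth manifold $M$, write $\Diff(M,\partial)$ for the topological group of orientation-preserving diffeomorphisms supported in the interior of $M$. Write $\TDiff(M,\partial)$ for the subgroup that acts trivially on $H_*(M;\bZ)$, and omit $\partial$ when $M$ is closed. We call $\pi_0\TDiff(M,\partial)$ the \emph{Torelli group} and $B\TDiff(M,\partial)$ the \emph{Torelli space}. If $X$ is closed, then $X^\circ$ denotes the complement of an open ball in $X$.

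Suppose $X$ is closed and simply connected of even dimension at least $6$. Then its Torelli group is, up to finite groups, finitely generated and nilpotent \cite{Su}, and the higher homotopy groups of $\Diff(X)$ are finitely generated \cite{BKK}. Hence all Betti numbers of its Torelli space are finite. A basic problem in dimension $4$ is to find out how widespread infinite generation is. Building on work of Budney--Gabai \cite{BG} and Watanabe \cite{Wat}, Lin, Xie, and Zhang showed that a $1$--handle often forces it.

\begin{Theorem}[\cite{LXZ}]\label{Thm-LXZ}
Let $\hat M$ be a compact connected $4$--manifold with boundary that is aspherical, or is the product of an interval and a $3$--manifold with boundary. Then the center of $\pi_0\Diff((S^1\times D^3)\natural\hat M,\partial)$ has infinite rank.
\end{Theorem}

The intersection forms of these manifolds vanish on spherical classes. This paper treats the opposite situation. Our main result says that one $S^2\times S^2$ summand forces infinite generation, with no help from the fundamental group.

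\begin{Theorem}\label{Thm-main}
Let $N$ be a closed simply connected $4$--manifold with $b_2(N)>0$. Let $X=N\#(S^2\times S^2)$ and $p=\min(b^+(X),b^-(X))$. Then
\[
\dim H_i(B\TDiff(X);\bQ)=\infty
\]
for some $i\le p+3$. If the signature $\sigma(X)$ is nonzero, this holds for some $i\le p+1$.
\end{Theorem}

Nothing is assumed about the smooth structure or the gauge-theoretic invariants of $N$.

\begin{remark}
Apply the Serre spectral sequence to $B\TDiff(X)\to B\pi_0\TDiff(X)$. Theorem \ref{Thm-main} then shows that either the Torelli group of $X$ is not of type $FP_{p+3}$, or $\pi_j\Diff(X)$ has infinite rank for some $1\le j\le p+2$.
\end{remark}

\begin{Example}
Theorem \ref{Thm-main} applies to $\#^g(S^2\times S^2)$ for every $g\ge2$, and to $m\CP^2\#n\CPb$ whenever $m,n\ge1$ and $m+n\ge3$.
\end{Example}

In general our proof does not determine the degree $i$, and it says nothing when $N$ is a homotopy sphere. When $p=1$ it gives explicit classes, and we obtain the next two theorems.

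\begin{Theorem}\label{Thm-rational}
Let $X=\CP^2\#k\CPb$ with $k\ge2$. Then $\pi_1\Diff(X)$ has infinite rank. Moreover, for every symplectic form $\omega$ on the oriented manifold $X$, the cokernel of $\pi_1\Symp(X,\omega)\to\pi_1\Diff(X)$ has infinite rank.
\end{Theorem}

\begin{remark}
By Moser's fibration, this cokernel embeds in the fundamental group, based at $\omega$, of the space of symplectic forms cohomologous to $\omega$. That group therefore contains a free abelian group of infinite rank. This applies to every del Pezzo surface of degree at most $7$.
\end{remark}

\begin{Theorem}\label{Thm-handle}
Let $\hat M=(\CP^2\#k\CPb)^\circ$ with $k\ge2$, and let $M=(S^1\times D^3)\natural\hat M$. Then the abelianization of $\pi_0\TDiff(M,\partial)$ has infinite rank.
\end{Theorem}

The mapping classes in Theorem \ref{Thm-handle} slide exceptional spheres over the $1$--handle. They differ from those in Theorem \ref{Thm-LXZ}, and we do not claim that they are central or homotopic to the identity.

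Gauge theory has produced many examples of infinite generation; see \cite{KoS} for a survey. Ruberman \cite{Ru} found infinitely generated Torelli groups. Baraglia \cite{BaM} and Konno \cite{Ko} found infinitely generated mapping class groups, and Konno \cite{Ko} and Auckly--Ruberman \cite{AR} treated higher homology and homotopy groups. These constructions start from infinitely many exotic manifolds that become diffeomorphic after stabilization. Baraglia \cite{BaK} proved that $\pi_1\Diff(K3)$ has infinite rank, and Lin \cite{Lin} extended this to a class that includes elliptic surfaces, using embedded spheres and a nonzero Seiberg--Witten invariant of the fiber. The instability theorem of Konno--Lin \cite{KL} applies to every $N$, but it concerns large numbers of stabilizations. Loops of diffeomorphisms that are not symplectic were found by Kronheimer \cite{Kr}, Smirnov \cite{Sm}, and Lin \cite{Lin}, and we use Taubes's vanishing theorem as they do. To our knowledge, Theorems \ref{Thm-main} and \ref{Thm-handle} are new, and Theorem \ref{Thm-rational} is new at least in the del Pezzo range $2\le k\le 8$.

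The proof of Theorem \ref{Thm-main} runs as follows. A characteristic class $c\in H^2(X;\bZ)$ with $c^2<0$ defines a wall of codimension $p$ in the Grassmannian of maximal positive subspaces of $H^2(X;\bR)$. We choose a group $\Gamma\cong\bZ^p$ of isometries that preserves a flat crossing this wall once. The Seiberg--Witten equations show that the product of the wall with a Segre class $s_j$ of the Dirac index vanishes on the Torelli space. By compactness, it vanishes even among cochains that have finite support along the orbits of $\Gamma$. If the Betti numbers were finite, a spectral sequence would show that multiplication by the wall is injective, so $s_j$ would be zero. But a circle action on the second Hirzebruch surface gives a family on which $s_j\ne0$.

Several ingredients come from earlier work. Proposition \ref{prop_constraint} is a relative form of a theorem of Baraglia \cite[Theorem 1.1]{BaC}, and we follow his proof; it is closely related to the wall-crossing formula of Li--Liu \cite{LL}. The use of walls to study diffeomorphisms goes back to Friedman--Morgan \cite{FM} and Ruberman \cite{Ru}. The idea of intersecting flats with walls is due to Millson--Raghunathan \cite{MR}, and Tshishiku \cite{Ts} applied it to manifold bundles. Lemma \ref{lem_cover} is in the spirit of Milnor's duality for infinite cyclic covers \cite{Mi}.

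All manifolds below are smooth and oriented. We identify $H_2$ with $H^2$ for closed $4$--manifolds. Cohomology has rational coefficients unless others are shown.

\section{The Seiberg--Witten equations for families}

\subsection{Notation and conventions}
In this section $X$ is a closed connected $4$--manifold with arbitrary fundamental group. A \emph{family} over a space $W$ is a bundle $E\to W$ with fiber $X$ and structure group $\Diff(X)$. A \emph{\spinc{} family} also carries a \spinc{} structure on the vertical tangent bundle $T_vE$. Every integral lift $c$ of $w_2(T_vE)$ is the first Chern class of such a structure.

Write $\int$ for integration along the fibers. When $W$ is a finite complex, the Dirac operators have an index $D\in K(W)$ of rank $d=(c^2-\sigma(X))/8$, where the square is taken on a fiber. By the families index theorem \cite{AS},
\begin{equation}\label{eqn_index}
\ch(D)=\int e^{c/2}\hat A(T_vE).
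\end{equation}
The \emph{Segre classes} are $s_j=c_j(-D)\in H^{2j}(W)$. Formula \eqref{eqn_index} defines them over an arbitrary base. In particular,
\begin{equation}\label{eqn_segre}
s_1=-\ch_1(D)=-\frac1{48}\int\big(c^3-c\,p_1(T_vE)\big),\qquad s_2=\frac12\ch_1(D)^2+\ch_2(D).
\end{equation}

A \emph{parameter} for a family consists of a fiberwise metric and a fiberwise self-dual $2$--form $\eta$. The Seiberg--Witten equations on a fiber are
\begin{equation}\label{eqn_SW}
D_A\phi=0,\qquad F_A^++i\eta=q(\phi),
\end{equation}
where $A$ is a connection on the determinant line bundle and $q$ is the usual quadratic map \cite{Mo}. A \emph{solution} may be reducible or irreducible.

Let $H^+\to W$ be the bundle of harmonic self-dual forms. The harmonic part of $i(F_A^++i\eta)$ does not depend on $A$. It is the section
\[
h=2\pi c^+-\eta^{\mathrm{harm}}
\]
of $H^+$. There is a reducible solution wherever $h$ vanishes. So if $H^+$ is oriented and there are no solutions over $W_0\subset W$, we have a relative Euler class
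\[
e(H^+,h)\in H^{b^+(X)}(W,W_0).
\]

\subsection{Two consequences of compactness}

\begin{Lemma}\label{lem_finite}
Fix a compact set of metrics on $X$ and an integer $m$, and take $\eta=0$. Only finitely many \spinc{} structures with $c^2=m$ admit a solution for some metric in the set.
\end{Lemma}

\begin{proof}
The Weitzenb\"ock formula bounds $\|F_A^+\|_{L^2}$ in terms of the scalar curvature. Hence $\|c^+\|$ is bounded, and so is $\|c^-\|^2=\|c^+\|^2-m$. Thus $c$ lies in a bounded subset of $H^2(X;\bR)$.
\end{proof}

\begin{Proposition}\label{prop_constraint}
Let $(W,W_0)$ be a finite CW pair. Consider a \spinc{} family over $W$ of index $d$, with $H^+$ oriented, and a parameter that has no solutions over $W_0$. Then
\[
e(H^+,h)\cup s_j=0\in H^{b^+(X)+2j}(W,W_0)
\]
for every $j\ge0$ such that $j>-d$.
\end{Proposition}

\begin{proof}
We use the finite-dimensional approximation of Bauer--Furuta \cite{BF}; see \cite{BK} for its construction in families.

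The operator $d^+$ maps the coexact $1$--forms isomorphically onto the orthogonal complement of $H^+$ in the self-dual forms. So there is a fiberwise connection $A_0$ with $F_{A_0}^++i\eta=-ih$. For a spinor $\phi$ and an imaginary \emph{coexact} $1$--form $a$, set
\[
\mu(\phi,a)=\big(D_{A_0+a}\phi,\ d^+a-ih-q(\phi)\big).
\]
After completing in $L^2_4$ and $L^2_3$, this is an $S^1$--equivariant map of Hilbert bundles over $W$. It has the form $l+\kappa$, where $l=(D_{A_0},d^+)$ is linear and Fredholm, and $\kappa$ takes bounded sets to precompact sets.

The zeros of $\mu$ are solutions of \eqref{eqn_SW}. By the standard a priori estimates, they lie in the interior of a ball bundle $\mathbb B$. Let $K$ be the union of the boundary sphere bundle and $\mathbb B|_{W_0}$. The map $\mu$ is proper on $\mathbb B$ and has no zeros on $K$, so $\|\mu\|\ge\epsilon$ on $K$ for some $\epsilon>0$.

Choose a finite-rank complex subbundle $V'$ of the negative spinors that is transverse to the image of $D_{A_0}$, and a trivial finite-rank subbundle $U'$ of the image of $d^+$. Let $P$ be the orthogonal projection onto $V'\oplus U'\oplus iH^+$. Take $V'$ and $U'$ so large that $\|\kappa-P\kappa\|<\epsilon$ on $\mathbb B$. Put $V=D_{A_0}^{-1}(V')$ and $U=(d^+)^{-1}(U')$, so that $D=V-V'$. Then
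\[
f=l+P\kappa:\ \mathbb B\cap(V\oplus U)\longrightarrow V'\oplus U'\oplus iH^+
\]
is equivariant and has no zeros on $K$. On the fixed set of $S^1$ it is given by $f(0,a)=(0,d^+a,-ih)$.

Write $H^*_{S^1}(\mathrm{pt})=\bQ[z]$, and let $\tau$ denote equivariant Thom classes. By the Thom isomorphism,
\[
f^*(\tau_{V'}\tau_{U'}\tau_{H^+})=\beta\,\tau_V\tau_U\qquad\text{for some }\beta\in H^*(W,W_0)[z].
\]
Restrict this identity to the fixed set. Since $d^+:U\to U'$ is an isomorphism, we obtain
\[
\pm\, e(H^+,h)\,e_{S^1}(V')=\beta\, e_{S^1}(V).
\]
If $V$ has rank $r$, then $e_{S^1}(V)=z^r+c_1(V)z^{r-1}+\cdots$, which is invertible in $H^*(W)[z,z^{-1}]$. Therefore
\[
\beta=\pm\sum_{j\ge0}e(H^+,h)\,s_j\,z^{-d-j}.
\]
The class $\beta$ contains no negative powers of $z$, and the result follows.
\end{proof}

\section{Spectral sequence from a free abelian cover}

Let $\Gamma=\bZ^p$ and $R=\bQ[\Gamma]$.

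\begin{Definition}
For a $\Gamma$--space $Y$, let $C_f^*(Y)$ be the complex of rational singular cochains $\alpha$ with the following property: for each singular simplex $\Delta$, we have $\alpha(\gamma\Delta)=0$ for all but finitely many $\gamma\in\Gamma$. Denote its cohomology by $H_f^*(Y)$.
\end{Definition}

Sending $\alpha$ to the map $\Delta\mapsto\sum_\gamma\alpha(\gamma^{-1}\Delta)\gamma$ identifies $C_f^*(Y)$ with $\Hom_R(C_*(Y;\bQ),R)$. Hence $H_f^*$ is invariant under equivariant homotopy. If $Y\to B$ is a regular $\Gamma$--cover, then $H_f^*(Y)$ is the cohomology of $B$ with local coefficients in $R$. The cup product makes $H_f^*(Y)$ a module over $H^*(Y)$.

We call a subset $Y_0\subset Y$ \emph{absorbing} if, for each singular simplex $\Delta$, it contains $\gamma\Delta$ for all but finitely many $\gamma$. In this case $C^*(Y,Y_0)\subset C_f^*(Y)$, and we get a map of $H^*(Y)$--modules
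\[
H^*(Y,Y_0)\to H_f^*(Y).
\]
For example, $\bR^p\setminus\{0\}$ is absorbing in $\bR^p$. Let $\nu_0\in H_f^p(\bR^p)$ be the image of the orientation class in $H^p(\bR^p,\bR^p\setminus\{0\})$.

\begin{Lemma}\label{lem_cover}
Let $Y\to B$ be a regular $\Gamma$--cover of a CW complex, and let $\pi:Y\to\bR^p$ be an equivariant map. Suppose $H_i(Y;\bQ)$ is finite-dimensional for $n\le i\le n+p-1$. Then the map
\[
H^n(Y)\to H_f^{n+p}(Y),\qquad s\mapsto\pi^*\nu_0\cup s,
\]
is injective.
\end{Lemma}

\begin{proof}
We may replace the induced map $B\to T^p=\bR^p/\Gamma$ by a fibration. Its fiber is homotopy equivalent to $Y$. Give $T^p$ a cell structure with one $p$--cell, which contains the image of $0$ in its interior. The Serre spectral sequence with coefficients in $R$ is
\[
E_2^{a,i}=H^a\big(\Gamma;\Hom_\bQ(H_i(Y;\bQ),R)\big)\ \Longrightarrow\ H_f^{a+i}(Y).
\]
For $n\le i\le n+p-1$, the coefficient module is $H^i(Y)\otimes R$ with the diagonal action. This is a finitely generated free $R$--module, with a basis contained in $H^i(Y)\otimes1$. Now $H^a(\Gamma;R)=H_c^a(\bR^p)$ vanishes for $a\ne p$, and $H^p(\Gamma;-)$ is the functor of coinvariants. So in this range of $i$ we have $E_2^{a,i}=0$ for $a\ne p$, and $s\mapsto[s\otimes1]$ is an isomorphism from $H^i(Y)$ to $E_2^{p,i}$.

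The class $\pi^*\nu_0\cup s$ is represented by a cocycle that vanishes on the simplices missing $\pi^{-1}(0)$. Hence it has filtration $p$. By the Thom isomorphism over the $p$--cell, it is represented in $E_1^{p,n}=H^n(Y)\otimes R$ by $\pm s\otimes1$.

A differential $d_r$ into $E_r^{p,n}$, with $r\ge2$, has source $E_r^{p-r,n+r-1}$. This group is zero for $r>p$, and it is zero for $2\le r\le p$ by the first paragraph. No differential leaves column $p$. Thus $E_\infty^{p,n}=E_2^{p,n}$, which proves the lemma.
\end{proof}

\section{A family with nonzero Segre classes}\label{sec_family}

\subsection{Segre classes on the Torelli space}\label{subsec_universal}
Let $X$ be closed and simply connected. Consider a family $E\to W$ over a connected base with structure group $\TDiff(X^\circ,\partial)$. It contains a product $W\times D^4$. For $\Lambda=\bZ$, $\bZ/2$, or $\bQ$, the relative Serre spectral sequence shows that restriction to a fiber gives an isomorphism
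\[
H^2(E,W\times D^4;\Lambda)\cong H^2(X;\Lambda).
\]
Therefore each $c\in H^2(X;\bZ)$ has a unique extension to $E$ that vanishes on $W\times D^4$. The class $w_2(T_vE)$ also vanishes there. So if $c$ is characteristic, its extension is a lift of $w_2(T_vE)$. In this way we obtain universal classes
\[
s_j(c)\in H^{2j}(B\TDiff(X^\circ,\partial)).
\]

\subsection{The computation}
A bundle with structure group $\Diff((S^2\times S^2)^\circ,\partial)$ induces a family with fiber $N\#(S^2\times S^2)$, by connected sum with the product family of $N$.

\begin{Proposition}\label{prop_family}
There are a simply connected space $B_1$, a bundle over $B_1$ with structure group $\Diff((S^2\times S^2)^\circ,\partial)$, and a class $t\in H^2(B_1)$ with $t^2\ne0$, such that the following holds. Let $S\in H^2(S^2\times S^2;\bZ)$ be the class of a suitable one of the two factors, suitably oriented. Let $N$ be closed and simply connected, and let $c_N\in H^2(N;\bZ)$ be characteristic. Then the induced family with fiber $N\#(S^2\times S^2)$ satisfies
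\[
s_1(c_N+2nS)=-\frac{n^3-n}{6}\,t,\qquad s_2(c_N+2nS)=\frac{n^6}{72}\,t^2+r(n),
\]
where $r$ is a polynomial of degree at most $4$ with coefficients in $H^4(B_1)$.
\end{Proposition}

\begin{proof}
Let $x$ and $t$ be the hyperplane classes of the two factors of $\CP^1\times\CP^\infty$, and let $L$ be the line bundle with $c_1(L)=2x+t$. The projectivization $E_1=\mathbb P(\mathbb C\oplus L)$ is a family over $\CP^\infty$. Its fiber is the second Hirzebruch surface, which is diffeomorphic to $S^2\times S^2$.

Let $2y$ be the first Chern class of the tangent bundle along the fibers of $E_1\to\CP^1\times\CP^\infty$. The projective bundle formula gives
\[
H^*(E_1)=\bQ[t,x,y]/\big(x^2,\ 4y^2-t^2-4xt\big).
\]
On a fiber of the family, $y$ restricts to an integral class $S$ with $S^2=0$ and $S\cdot x=1$. So $S$ is the class of a factor of $S^2\times S^2$, up to sign. The bundle $T_vE_1$ is a sum of line bundles with Chern classes $2x$ and $2y$. Its Euler and Pontryagin classes are therefore
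\[
e=4xy,\qquad p_1=4y^2=t^2+4xt.
\]
We have $\int xy=1$, and classes of degree less than $4$ integrate to zero. Hence
\begin{equation}\label{eqn_integrals}
\int y^2=\int p_1=0,\qquad\int y^3=t,\qquad\int y\,p_1=4t.
\end{equation}

Let $B_1$ be the universal cover of the oriented frame bundle of $T_vE_1$. Since $E_1$ is simply connected, this cover has degree at most $2$, so it is injective on rational cohomology. The ring $H^*(\SO(4))$ is exterior on two classes of degree $3$, which transgress to $e$ and $p_1$. Thus the kernel of $H^4(E_1)\to H^4(B_1)$ is spanned by $e$ and $p_1$. The classes $t^2,xt,yt,xy$ form a basis of $H^4(E_1)$, and it follows that $t^2\ne0$ in $H^4(B_1)$.

Pull back $E_1\to\CP^\infty$ along $B_1\to E_1\to\CP^\infty$. The resulting family has a tautological section with a vertical framing. A tubular neighborhood of this section reduces the structure group to $\Diff((S^2\times S^2)^\circ,\partial)$. Let $y_0\in H^2(B_1)$ be the restriction of $y$ to the section. The extension of $S$ from Section \ref{subsec_universal} is $y-y_0$. By \eqref{eqn_integrals},
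\[
\int(y-y_0)^3=t,\qquad\int(y-y_0)\,p_1=4t.
\]
For $c=2n(y-y_0)$ we get $\ch_1(D)=(8n^3-8n)t/48=(n^3-n)t/6$. By \eqref{eqn_index}, the class $\ch_2(D)$ is a polynomial in $n$ of degree at most $4$.

Finally, the family with fiber $N\#(S^2\times S^2)$ is fiberwise cobordant to the disjoint union of this family and $B_1\times N$. The class $c$ and the stable vertical tangent bundle extend over the cobordism. The product family contributes nothing to \eqref{eqn_index} in positive degrees. So $\ch_1(D)$ and $\ch_2(D)$ are unchanged by the connected sum, and \eqref{eqn_segre} gives the result.
\end{proof}

\section{Proof of Theorem \ref{Thm-main}}

Let $X=N\#(S^2\times S^2)$ and $H=H^2(X;\bZ)$. Orient $X$ so that $\sigma(X)\le0$. Then $H$ has signature $(p,q)$ with $p\le q$. We recall which isometries of $H$ are known to be smooth.

\begin{Theorem}[Wall \cite{Wall}]\label{Thm-Wall}
Let $N$ be closed and simply connected, and let $S$ be the class of a factor of $S^2\times S^2$.
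\begin{enumerate}
\item If $v\in H^2(N;\bZ)$ has even square, then the isometry
\[
w\mapsto w+(w\cdot S)v-(w\cdot v)S-\tfrac12v^2(w\cdot S)S
\]
of $H$ is induced by a diffeomorphism of $X$.
\item If $N$ is indefinite, then every isometry of $H$ is induced by a diffeomorphism of $X$.
\end{enumerate}
\end{Theorem}

After an isotopy, these diffeomorphisms lie in $\Diff(X^\circ,\partial)$.

If $N$ is definite, then $p=1$, and Theorem \ref{Thm-main} holds with $i=2$ by Proposition \ref{prop_independent} below. For the rest of this section, assume that $N$ is indefinite. Then $p\ge2$.

\subsection{A flat that crosses a wall}
Let $c\in H$ satisfy $c^2<0$.

\begin{Lemma}\label{lem_basis}
There are mutually orthogonal vectors $u_1,\dots,u_p,v_1,\dots,v_p\in H\otimes\bQ$ such that for every $i$,
\[
u_i^2>0>v_i^2,\qquad c\cdot u_i=0,\qquad c\cdot v_i\ne0,
\]
and $-u_i^2v_i^2$ is not a square in $\bQ$.
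\end{Lemma}

\begin{proof}
The space $c^\perp$ has signature $(p,q-1)$. Choose orthogonal positive vectors $u_1,\dots,u_p$ in it. Their orthogonal complement $V_1\subset H\otimes\bQ$ is negative definite, has dimension $q$, and contains $c$.

Suppose that $v_1,\dots,v_{i-1}$ have been chosen. Let $V_i$ be their orthogonal complement in $V_1$, and suppose that the projection $c_i$ of $c$ to $V_i$ is nonzero. If $\dim V_i\ge2$, take a nonzero $w\in V_i$ orthogonal to $c_i$, and put $v_i=c_i+rw$ with $r\in\bQ\setminus\{0\}$. Then $c\cdot v_i=c_i^2\ne0$, and $c_{i+1}\ne0$ because $v_i$ is not parallel to $c_i$.

The polynomial $c_i^2+r^2w^2$ in $r$ has a simple root modulo infinitely many primes. For each of these primes, it takes a value of valuation exactly one. Hence its values lie in infinitely many classes modulo squares, and we can make $v_i^2$ avoid any finite set of classes. In particular, we can arrange that $-u_i^2v_i^2$ is not a square.

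If $q>p$, this constructs all the vectors. If $q=p$, then $V_p$ is a line, and we put $v_p=c_p$. The product $v_{p-1}^2v_p^2$ equals the discriminant of $V_{p-1}$ modulo squares. So the condition on $v_p$ holds as soon as $v_{p-1}^2$ avoids one further class.
\end{proof}

Let $\Gr$ be the space of positive definite $p$--dimensional subspaces of $H\otimes\bR$. It is contractible, and we fix an orientation of its tautological bundle. Orthogonal projection of $c$ gives a section $c^+$ of this bundle. Its zero set is the \emph{wall} $\Gr_c$. Let $\nu_c\in H^p(\Gr,\Gr\setminus\Gr_c)$ be the relative Euler class of this section.

\begin{Lemma}\label{lem_flat}
There are a group $\Gamma\cong\bZ^p$ of isometries of $H$ and an equivariant map $\varphi:\bR^p\to\Gr$ with the following properties.
\begin{enumerate}
\item The classes $\gamma c$, for $\gamma\in\Gamma$, are distinct.
\item The set $\Gr\setminus\Gr_c$ is absorbing, and $\varphi^*\nu_c=\pm\nu_0$ in $H_f^p(\bR^p)$.
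\end{enumerate}
\end{Lemma}

\begin{proof}
The form on the plane spanned by $u_i$ and $v_i$ is a multiple of the norm form of the real quadratic field $\bQ\big(\sqrt{-u_i^2v_i^2}\big)$. Multiplication by a totally positive unit other than $1$ is an isometry of this plane. Extend it by the identity on the orthogonal complement. The extension preserves a lattice commensurable with $H$, so some positive power $\gamma_i$ of it preserves $H$. Let $\Gamma$ be the free abelian group generated by $\gamma_1,\dots,\gamma_p$.

Rescale $u_i$ and $v_i$ to real vectors $\hat u_i$ and $\hat v_i$ with squares $1$ and $-1$. On their span, $\gamma_i$ is a hyperbolic rotation through some $\lambda_i\ne0$. Define $\varphi(r_1,\dots,r_p)$ to be the span of the orthonormal vectors
\[
\cosh(\lambda_ir_i)\,\hat u_i+\sinh(\lambda_ir_i)\,\hat v_i,\qquad i=1,\dots,p.
\]
This map is equivariant. In the displayed frame, the section $\varphi^*c^+$ has coordinates $\sinh(\lambda_ir_i)\,(c\cdot\hat v_i)$. It vanishes only at the origin, and it does so transversely. This gives the formula in (2). If $\gamma$ fixes $c$, then $\varphi(\gamma\cdot0)=\gamma\varphi(0)$ lies on the wall, so $\gamma$ is trivial. This proves (1).

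Let $K\subset\Gr$ be compact. If $\gamma K$ meets $\Gr_c$, then $\gamma^{-1}c$ is orthogonal to some point of $K$. The vectors of square $c^2$ with this property form a bounded subset of $H\otimes\bR$. By (1), there are only finitely many such $\gamma$. Hence $\Gr\setminus\Gr_c$ is absorbing.
\end{proof}

\subsection{The Betti numbers}

\begin{Proposition}\label{prop_betti}
Let $c\in H$ be characteristic with $c^2<0$, and put $d=(c^2-\sigma(X))/8$. Suppose that $j\ge1$, $j>-d$, and $s_j(c)\ne0$. Then $H_i(B\TDiff(X^\circ,\partial);\bQ)$ is infinite-dimensional for some $i$ with $2j\le i\le2j+p-1$.
\end{Proposition}

\begin{proof}
Take $\Gamma$ and $\varphi$ from Lemma \ref{lem_flat}, and let $G\subset\Diff(X^\circ,\partial)$ be the preimage of $\Gamma$. By Theorem \ref{Thm-Wall}(2), the map $G\to\Gamma$ is surjective. Let $B$ be a CW model for $BG$, and choose a fiberwise metric on the associated family $E\to B$. We take $\eta=0$.

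Let $Y\to B$ be the $\Gamma$--cover, so that $Y$ is a model for $B\TDiff(X^\circ,\partial)$. A point of $Y$ is a point $b\in B$ together with a marking $m:H^2(E_b;\bZ)\to H$ from a distinguished $\Gamma$--orbit of markings. The period map
\[
\Pi:Y\to\Gr,\qquad(b,m)\mapsto m\big(H^+(E_b)\big),
\]
is equivariant. The orientation of the tautological bundle orients $H^+$ over $Y$.

Let $Y_0$ be the set of points $(b,m)$ such that the equations on $E_b$ have no solution for the class $m^{-1}c$. For a singular simplex $\Delta$, the translate $\gamma\Delta$ lies in $Y_0$ exactly when there are no solutions over $\Delta$ for the class $\gamma^{-1}c$. By Lemmas \ref{lem_finite} and \ref{lem_flat}(1), the set $Y_0$ is absorbing.

The relative Euler class $e(H^+,h)\in H^p(Y,Y_0)$ equals $\Pi^*\nu_c$. Every homology class of $(Y,Y_0)$ comes from a map of a finite CW pair. Therefore Proposition \ref{prop_constraint} shows that $\Pi^*\nu_c\cup s_j(c)$ vanishes in $H^{p+2j}(Y,Y_0)$. Since $Y_0$ is absorbing,
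\begin{equation}\label{eqn_vanish}
\Pi^*\nu_c\cup s_j(c)=0\in H_f^{p+2j}(Y).
\end{equation}

Choose an equivariant map $\pi:Y\to\bR^p$. The maps $\Pi$ and $\varphi\circ\pi$ correspond to sections of the bundle $Y\times_\Gamma\Gr\to B$, whose fiber is contractible. So they are equivariantly homotopic, and $\Pi^*\nu_c=\pm\pi^*\nu_0$ in $H_f^p(Y)$. If all the homology groups in the statement were finite-dimensional, then Lemma \ref{lem_cover} and \eqref{eqn_vanish} would give $s_j(c)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-main}]
The indefinite unimodular lattice $H^2(N;\bZ)$ has characteristic vectors of every square congruent to $\sigma(N)$ modulo $8$. If the lattice is even, take the vectors $(2,2m)$ in a hyperbolic summand. If it is odd, take $(2m+1,2m-1,1,\dots,1)$ in a diagonal basis whose first two vectors have squares $1$ and $-1$.

Suppose $\sigma(X)<0$. Choose a characteristic $c_N$ with $c_N^2=\sigma(X)$, and let $c=c_N+4S$. Then $c^2<0$ and $d=0$. Proposition \ref{prop_family} gives $s_1(c)\ne0$, so Proposition \ref{prop_betti} applies with $j=1$.

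Suppose $\sigma(X)=0$. Choose a characteristic $c_N$ with $c_N^2=-8$, and let $c=c_N+2nS$. Then $c^2=-8$ and $d=-1$. Proposition \ref{prop_family} gives $s_2(c)\ne0$ for large $n$, so Proposition \ref{prop_betti} applies with $j=2$.

Thus $B\TDiff(X^\circ,\partial)$ has an infinite Betti number in some degree $i_0$. Here $i_0\le p+1$ in the first case, and $i_0\le p+3$ in the second.

It remains to fill in the ball. By isotopy extension, $B\TDiff(X^\circ,\partial)$ is weakly equivalent to the oriented vertical frame bundle of the universal family over $B\TDiff(X)$. This space is a principal $\SO(4)$--bundle over an $X$--bundle, and both Serre spectral sequences have constant coefficients. If the Betti numbers of $B\TDiff(X)$ were finite in all degrees at most $i_0$, the same would hold for $B\TDiff(X^\circ,\partial)$. This is a contradiction.
\end{proof}

\section{The case $b^+=1$}

In this section $N$ is closed, simply connected, and negative definite, with $b=b_2(N)>0$. As before, $X=N\#(S^2\times S^2)$. The choice $N=\#^{k-1}\CPb$ gives $X\cong\CP^2\#k\CPb$.

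\subsection{Notation and conventions}
By Donaldson's theorem \cite{Do}, the lattice $H^2(N;\bZ)$ has an orthogonal basis $e_1,\dots,e_b$ with $e_i^2=-1$. Let $S$ be as in Proposition \ref{prop_family}, and put
\[
\mathfrak c_n=e_1+\dots+e_b+2nS,\qquad n\in\bZ.
\]
These classes are characteristic. They all have square $-b$ and index $d=0$. Theorem \ref{Thm-Wall}(1), with $v=2(e_1+\dots+e_b)$, gives $f\in\Diff(X^\circ,\partial)$ such that
\[
f_*\mathfrak c_n=\mathfrak c_{n+b}.
\]
If $E$ is a family whose structure group acts trivially on homology, let $E^{(m)}$ be the family obtained by conjugating the transition functions by $f^m$. The equations for $\mathfrak c_n$ on $E^{(m)}$ are the equations for $\mathfrak c_{n-bm}$ on $E$.

The class $S$ pairs nontrivially with every class of positive square. We orient each line $H^+$ so that its positive vectors pair positively with $S$. If a symplectic form $\omega$ is given, we may assume that $S\cdot[\omega]>0$, because Proposition \ref{prop_family} remains true when $(S,t)$ is replaced by $(-S,-t)$.

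The next two lemmas apply to families with fiber $X$ or $(S^1\times S^3)\#X$, whose structure groups act trivially on homology.

\begin{Lemma}\label{lem_far}
Fix a family over a compact base with a fiberwise metric, and take $\eta=0$. There is an integer $n_0\ge2$ such that if $|n|\ge n_0$, then there are no solutions for $\mathfrak c_n$, and $h$ has the same sign as $n$.
\end{Lemma}

\begin{proof}
The first claim follows from Lemma \ref{lem_finite}. For the second, note that $h=2\pi(\mathfrak c_0^++2nS^+)$, and that $S^+$ is positive and bounded away from zero.
\end{proof}

\begin{Lemma}\label{lem_sides}
Consider a \spinc{} family of index $0$ over a compact oriented $3$--manifold $W$. Suppose that a parameter over $\partial W$ has no solutions. Let $\partial_+W$ be the union of the boundary components on which $h>0$. Then $\langle s_1,[\partial_+W]\rangle=0$.
\end{Lemma}

\begin{proof}
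Extend the parameter over $W$. Up to sign, $e(H^+,h)\in H^1(W,\partial W)$ is the coboundary of the indicator function of $\partial_+W$. Apply Proposition \ref{prop_constraint} with $j=1$, and evaluate on $[W,\partial W]$.
\end{proof}

\subsection{Loops of diffeomorphisms}
We use the following vanishing result of Taubes \cite{Ta}. Let $\omega$ be a symplectic form on $X$. Choose a compatible metric, and let $A_\omega$ be the canonical connection on the anticanonical bundle. If $(c-c_1(X,\omega))\cdot[\omega]<0$ and $r$ is large, then \eqref{eqn_SW} has no solutions for the class $c$ and the perturbation
\[
\eta=iF_{A_\omega}^++r\omega.
\]
The bound on $r$ is uniform on compact families of compatible metrics. For this perturbation,
\[
h\cdot[\omega]=2\pi\big(c-c_1(X,\omega)\big)\cdot[\omega]-r[\omega]^2<0.
\]
Recall that $S\cdot[\omega]>0$. It follows that there is an integer $n_1$, depending only on $\omega$, with the following property. If $n\le n_1$, then every family over $S^2$ with structure group $\Symp(X,\omega)$ has a parameter with no solutions for $\mathfrak c_n$ and with $h<0$. If no symplectic form is given, put $n_1=0$.

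The space $B_1$ is simply connected and $t\ne0$. So there is a map $S^2\to B_1$ on which $t$ is nonzero. Let $E\to S^2$ be the induced family with fiber $X$. By Proposition \ref{prop_family},
\begin{equation}\label{eqn_nonzero}
\langle s_1(\mathfrak c_n),[S^2]\rangle\ne0\qquad\text{for all }n\ge2.
\end{equation}
Fix a fiberwise metric on $E$, and take $n_0$ from Lemma \ref{lem_far}. Choose integers $m_1>m_2>\cdots$ such that
\begin{equation}\label{eqn_spacing}
bm_1+n_0\le n_1,\qquad b(m_j-m_{j+1})\ge2n_0.
\end{equation}

\begin{Proposition}\label{prop_independent}
The classes $[E^{(m_j)}]\in H_2(B\TDiff(X);\bZ)$ are linearly independent. If $\omega$ is given, then no nontrivial integral combination of them is the class of a family over $S^2$ with structure group $\Symp(X,\omega)$.
\end{Proposition}

\begin{proof}
Suppose that $\sum_{j\le J}a_j[E^{(m_j)}]$, with $a_J\ne0$, is zero or is the class of a symplectic family. Integral homology and oriented bordism agree in degree $2$. So there is a family $\mathcal E$ over a compact oriented $3$--manifold $W$, with structure group $\TDiff(X)$, whose boundary consists of $|a_j|$ copies of $E^{(m_j)}$ for each $j$, together with the symplectic family if there is one. The copies of $E^{(m_j)}$ are oriented according to the sign of $a_j$. After discarding closed components, $W$ has the homotopy type of a $2$--complex.

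Put $n=bm_J+n_0$. For $\Lambda=\bZ$ or $\bZ/2$, the Serre spectral sequence over each component of $W$ gives an exact sequence
\[
0\to H^2(W;\Lambda)\to H^2(\mathcal E;\Lambda)\to H^2(X;\Lambda)\to0.
\]
Also, $H^2(W;\bZ)\to H^2(W;\bZ/2)$ is surjective. Hence $\mathfrak c_n$ extends to an integral lift of $w_2(T_v\mathcal E)$, and $\mathcal E$ becomes a \spinc{} family. Over a boundary sphere, two \spinc{} structures that agree on a fiber differ by a line bundle from the base. Since $d=0$, they have the same class $s_1$.

On each copy of $E^{(m_j)}$, use the chosen metric and $\eta=0$. On the symplectic family, use Taubes's parameter. By \eqref{eqn_spacing},
\[
n-bm_J=n_0,\qquad n-bm_j\le-n_0\ \text{ for }j<J,\qquad n\le n_1.
\]
So there are no solutions over $\partial W$, and $\partial_+W$ consists exactly of the copies of $E^{(m_J)}$. Lemma \ref{lem_sides} now gives $a_J\langle s_1(\mathfrak c_{n_0}),[S^2]\rangle=0$ for the family $E$. This contradicts \eqref{eqn_nonzero}.
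\end{proof}

This completes the proof of Theorem \ref{Thm-main} for definite $N$.

\begin{proof}[Proof of Theorem \ref{Thm-rational}]
Consider the clutching loops of the families $E^{(m_j)}$. By Proposition \ref{prop_independent}, they are linearly independent in $\pi_1\Diff(X)$, and they remain so modulo the image of $\pi_1\Symp(X,\omega)$.
\end{proof}

\subsection{Attaching a $1$--handle}
Now let $N=\#^{k-1}\CPb$ and $M=(S^1\times D^3)\natural X^\circ$. Glue a second copy of $S^1\times D^3$ to $M$ to form $\overline M=(S^1\times S^3)\#X$. Let $\xi\in H^1(\overline M;\bZ)$ be dual to the nonseparating $3$--sphere.

Let $E\to W'$ be a family with fiber $\overline M$ and structure group $\TDiff(M,\partial)$, over a connected base. It contains the product $E_0=W'\times S^1\times D^3$. Since $H^i(M,\partial M;\Lambda)=0$ for $i<2$, restriction to a fiber gives an isomorphism
\[
H^2(E,E_0;\Lambda)\cong H^2(\overline M;\Lambda)=H^2(X;\Lambda)
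\]
for $\Lambda=\bZ$ or $\bZ/2$. As in Section \ref{subsec_universal}, the class $\mathfrak c_n$ has a canonical extension to $E$, and this extension lifts $w_2(T_vE)$.

The class $\xi$ on $E_0$ also extends to $E$, because its coboundary in $H^2(E,E_0;\bZ)$ vanishes on a fiber. The extension is unique, because $H^1(E,E_0;\bZ)=0$. Let $\theta$ generate $H^1(S^1;\bZ)$. We regard $E\times S^1\to W'\times S^1$ as a \spinc{} family with first Chern class
\begin{equation}\label{eqn_twist}
\mathfrak c_n+2\,\xi\cup\theta.
\end{equation}
Its restriction to each fiber is still $\mathfrak c_n$.

Let $S'$ be the class of the other factor of $S^2\times S^2$, with $S\cdot S'=1$. The class $\varepsilon=S'-e_1$ is represented by an embedded sphere of square $-1$ in $X^\circ$. Blowing it down gives a decomposition $M=M'\#\CPb$. Push the connected sum ball once around a loop in $M'$ that meets the cocore of the $1$--handle transversely in one point. This defines an element $g\in\TDiff(M,\partial)$. Let $T\to S^1$ be the mapping torus of $g$ on $\overline M$.

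\begin{Lemma}\label{lem_slide}
For the \spinc{} family $T\times S^1\to S^1\times S^1$ with the class \eqref{eqn_twist}, we have
\[
\langle s_1,[S^1\times S^1]\rangle=\pm\frac{n(n+1)}2.
\]
\end{Lemma}

\begin{proof}
Classes of degree $6$ vanish on $T$. So by \eqref{eqn_segre}, the number in question is
\[
\pm\tfrac18\big\langle\xi\cup(\mathfrak c_n^2-\tfrac13p_1),[T]\big\rangle.
\]
Let $\overline M{}'$ be the corresponding blow-down of $\overline M$. Then $T$ is obtained from $\overline M{}'\times S^1$ by fiberwise connected sum with $\CPb$ along the graph of the loop. This graph meets $S^3\times S^1$ transversely in one point. Hence $\xi$ is dual to a hypersurface $V\cong(S^3\times S^1)\#\CPb$, up to orientation, and $H_2(V;\bZ)$ is generated by $\varepsilon$. On $V$ we have $\mathfrak c_n^2=-(\mathfrak c_n\cdot\varepsilon)^2$ and $p_1/3=\sigma(V)=-1$. Since $\mathfrak c_n\cdot\varepsilon=2n+1$, the result follows.
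\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm-handle}]
Fix a fiberwise metric on $T$, and take $n_0$ from Lemma \ref{lem_far}. Choose integers $m_1>m_2>\cdots$ with $b(m_j-m_{j+1})\ge2n_0$. We claim that the elements $f^{m_j}gf^{-m_j}$ are linearly independent in $H_1(B\TDiff(M,\partial);\bZ)$, which is the abelianization of the Torelli group.

Suppose there is a relation with coefficients $a_1,\dots,a_J$, where $a_J\ne0$. Then there is a family over a compact oriented surface $W'$, with structure group $\TDiff(M,\partial)$, whose boundary consists of $|a_j|$ copies of $T^{(m_j)}$ for each $j$, oriented according to the sign of $a_j$. Put $n=bm_J+n_0$, and form the \spinc{} family over $W=W'\times S^1$ with the class \eqref{eqn_twist}.

Use the chosen metric and $\eta=0$ over $\partial W$. By Lemma \ref{lem_far}, there are no solutions over $\partial W$, and $\partial_+W$ consists of the tori that come from $T^{(m_J)}$. The diffeomorphism $f$ preserves $\xi$. Therefore Lemmas \ref{lem_sides} and \ref{lem_slide} give $a_J\,n_0(n_0+1)/2=0$, which is a contradiction.
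\end{proof}

\end{document}
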